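# Logarithmic fluctuations for colorings of type D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random colorings of the hexagonal lattice by the weights of the vector and half-spin representations of $\mathfrak{so}_{2N}$. Such a coloring is the gradient of a height function with $N$ components. For every $N\ge 3$ we prove that the variance of this function grows logarithmically, and we compute the entropy of the model. The case $N=3$ is the four-coloring model on the square lattice. The proof combines reflection positivity with the fusion relations of the Yangian, and does not use the Bethe ansatz.

**Contents.** 1. Introduction. 2. Height functions. 3. Lax modules. 4. Transfer matrices. 5. Sum rules. 6. Fluctuations.

## 1. Introduction

### 1.1. History

Many two-dimensional lattice models can be written as random height functions. Such a model is called rough when the variance of a height difference grows like the logarithm of the distance. For integer-valued heights this is now well understood in important cases. Roughness of the six-vertex model was proved in [DKMO, GL], and convergence to the Gaussian free field in [DKLM, OAI].

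The same behavior has long been predicted for heights with values in a weight lattice of higher rank. The first example is Baxter's three-coloring of the edges of the hexagonal lattice [Bax]. The next is the four-coloring of the edges of the square lattice, introduced by Read. Kondev and Henley [KH] argued that its three-component height function is rough, and that it is described by the $SU(4)$ Wess–Zumino–Witten model at level one. Its Bethe ansatz was worked out in [DN, JZ].

There are integrable models with orthogonal symmetry in every rank [SW, Res]. Bethe ansatz computations predict that those with symmetry $\mathfrak{so}_{2N}$ are critical, with central charge $N$ [dV]. These computations assume a pattern for the Bethe roots, or a strip free of zeros for the leading eigenvalue. The percolation arguments of [DKMO, GL] rely on monotonicity properties for which no higher-rank analogue is known. To our knowledge, the literature contains no proof of roughness for these orthogonal models, even for four-colorings.

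### 1.2. Our work

Fix $N\ge3$ and put $\eta=N-1$. Let
$$\mathcal V=\{\pm\varepsilon_1,\dots,\pm\varepsilon_N\},\qquad \mathcal S=\{\pm\tfrac12\}^N=\mathcal S^+\sqcup\mathcal S^-$$
be the weights of the vector representation and of the two half-spin representations. We consider functions $h:\mathbb Z^2\to\mathbb R^N$ with horizontal increments in $\mathcal V$ and with vertical increments in $\mathcal S^-$ and $\mathcal S^+$ on alternate rows. For $p\in[0,1]$, the face with lower left corner $z$ has weight
$$p\,\mathbf 1\big[h(z+e_1+e_2)-h(z)\in\mathcal S\big]+(1-p)\,\mathbf 1\big[h(z+e_2)-h(z+e_1)\in\mathcal S\big].\tag{1}$$
For $p=1$ this is the uniform measure on colorings of a hexagonal web of type D, in the sense of Bodish, Robert and Wagner [BRW].

We define the model on a torus of size $n\times 2m$, with partition function $Z_{n,m}$. Letting $m\to\infty$ gives a measure $\mu_n$ on a cylinder. A *plane measure* is a subsequential limit of the $\mu_n$.

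**Theorem A** (Theorem 6.3). *Let $N\ge3$ and $p\in[0,1]$. There are $c,C>0$ such that, for every plane measure, every unit vector $\xi\in\mathbb R^N$ and every $z=(x,y)\in\mathbb Z^2$,*
$$c\log(2+|y|)-C\ \le\ \operatorname{Var}\,\langle\xi,h(z)-h(0)\rangle\ \le\ C\log(2+|z|).$$

Thus each component of the height has variance of order $\log|z|$ in every non-horizontal direction. It follows that correlations between increments do not decay exponentially (Corollary 6.4).

**Theorem B** (Theorem 4.9). *For $N\ge3$ and $p\in[0,1]$,*
$$\lim_{n\to\infty}\lim_{m\to\infty}Z_{n,m}^{1/(2nm)}=2\eta\,\frac{\Gamma\big(1+\frac{p}{2\eta}\big)\,\Gamma\big(1+\frac{1-p}{2\eta}\big)}{\Gamma\big(\frac12+\frac{p}{2\eta}\big)\,\Gamma\big(\frac12+\frac{1-p}{2\eta}\big)}.$$

For $N=3$ and $p=1$ this equals $\Gamma(\frac14)/(\sqrt\pi\,\Gamma(\frac34))=1.669\ldots$, the value predicted for four-colorings.

**Remark 1.1.** We determine the order of the variance but not its leading constant, and we do not prove convergence to a free field. Our lower bound says nothing about exactly horizontal displacements.

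**Remark 1.2.** Several ingredients come from earlier work.

- The colorings, and the fact that they have a state sum without signs, are from [BRW]. Lemma 4.1 is a counterpart of this on the cylinder at $q=1$.
- A spectral representation of height differences is central in [DKLM].
- Reflection positivity is used as in [FILS].
- Solving fusion relations in a strip is the method of [KP, KNS]. There the absence of zeros is a hypothesis, while here it is proved.
- Obtaining correlations from an extra auxiliary line is an idea from [GKS, AK].

### 1.3. Results and Organization

Section 2 defines the model. Section 3 prepares the Yangian modules we need and shows that they are unitary.

In Section 4, unitarity makes the transfer matrices completely positive. This gives a strip in which the leading eigenvalue has no zeros and dominates all others. Theorem B follows.

Section 5 writes the variance as an integral against a positive measure $\nu$ on eigenvectors. We test $\nu$ with auxiliary lines whose spectral parameter is imaginary. Each line detects a fixed amount of mass, and lines with distant parameters detect almost disjoint parts of $\nu$.

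In Section 6, Harnack's inequality shows that the part detected at parameter $i\lambda$ contributes to the variance at distances beyond $e^{C|\lambda|}$. Counting these contributions gives the logarithm.

## 2. Height functions

**Convention 2.1.** The circumference $n$ is a multiple of $4$. Constants $c,C>0$ depend only on $N$ and $p$ and may change from line to line. The symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed.

**Definition 2.2.** A *height function* is a map $h:\mathbb Z^2\to\mathbb R^N$, up to an additive constant, such that

- $h(x+1,y)-h(x,y)\in\mathcal V$;
- $h(x,y+1)-h(x,y)$ lies in $\mathcal S^-$ for even $y$, and in $\mathcal S^+$ for odd $y$.

It lives on the $n\times2m$ torus if $h(z+ne_1)=h(z)$ and its increments are invariant under translation by $2me_2$. Its weight is then the product of (1) over the faces of the torus, and $Z_{n,m}$ is the sum of these weights.

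**Lemma 2.3.** *Let a face have bottom and top increments $v,v'$ and left and right increments $s,s'$.*

1. *If $v=v'$, then $s=s'$. The weight is $p$ if $\langle v,s\rangle=-\frac12$, and $1-p$ if $\langle v,s\rangle=\frac12$.*
2. *If $v\ne v'$, then $v\perp v'$, $\langle v,s'\rangle=-\frac12$, and the weight is $1$.*

*Proof.* We have $s'-s=v'-v$, and the coordinates of $s'-s$ lie in $\{0,\pm1\}$. The two diagonal increments are $s'+v$ and $s-v$. In the second case $\langle v,s'-s\rangle=-1$, so both belong to $\mathcal S$. ∎

**Example 2.4.** Let $p=1$ and add the diagonals $\{z,z+e_1+e_2\}$ to $\mathbb Z^2$. The dual graph is the hexagonal lattice. Each of its vertices sees one weight from each of $\mathcal V,\mathcal S^+,\mathcal S^-$, subject to a flow condition. Identifying an element of $\mathcal S$ with its set of negative coordinates gives the colorings of [BRW].

**Example 2.5.** Let also $N=3$, so that $\mathcal S^-=-\mathcal S^+$ has four elements. Deleting the horizontal edges leaves a square lattice. The increments around each of its faces are, up to a common sign, the four elements of $\mathcal S^+$. The model is therefore the uniform proper four-coloring of the edges of the dual square lattice.

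## 3. Lax modules

### 3.1. Background on the Yangian

Let $\mathfrak g=\mathfrak{so}_{2N}$ and $V=\mathbb C^{2N}$, with a real orthonormal basis. Put $P=\sum e_{ij}\otimes e_{ji}$, $Q=\sum e_{ij}\otimes e_{ij}$ and
$$R(u)=1-\frac Pu+\frac Q{u-\eta}.$$
Let $\Omega\in\mathfrak g\otimes\mathfrak g$ be the invariant tensor which acts on $V\otimes V$ as $P-Q$.

**Definition 3.1.** A *Lax module* of degree $k$ is a finite-dimensional space $W$ with a monic polynomial $L_W(w)=\sum e_{ij}\otimes L_{ij}(w)\in\operatorname{End}(V\otimes W)[w]$ of degree $k$ such that
$$R(u-v)L_1(u)L_2(v)=L_2(v)L_1(u)R(u-v).\tag2$$
It is *primitive* if $L_W(w)\neq0$ for every $w\in\mathbb C$. The shift $W[x]$ has Lax matrix $L_W(w+x)$. The tensor product $W\otimes W'$ has Lax matrix $L_W(w)L_{W'}(w)$.

The series $w^{-k}L_W(w)$ makes $W$ a module over the extended Yangian [AMR]. In particular $\mathfrak g$ acts on $W$, and $L_W(w)$ commutes with the action on $V\otimes W$. Subquotients are Lax modules of the same degree.

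**Example 3.2.** The half-spin modules $S^\pm$ and the vector module $V$ are primitive Lax modules, with
$$L_{S^\pm}(w)=w-\Omega,\qquad L_V(w)=w^2-\tfrac{\eta^2}4-w(P-Q)+\tfrac\eta2(P+Q).$$
If $u=w+\eta/2$, then $L_V(w)=u(u-\eta)R(u)$. In particular $L_V(-\eta/2)=\eta P$.

We use four known facts. The nodes of the Dynkin diagram are $1,\dots,\eta-1,+,-$, and $t$ denotes transposition in $V$.

**(Y1)** Every finite-dimensional simple module becomes a primitive Lax module after multiplication by a scalar series. On a simple Lax module, $L^t(w+\eta)L(w)=L(w)L^t(w+\eta)=z_W(w)$ is a scalar, and $z$ is multiplicative under tensor products [AMR].

**(Y2)** The Grothendieck ring is commutative [Kn].

**(Y3)** Let $W^a_k$ be the Kirillov–Reshetikhin module of highest weight $k\omega_a$, in primitive form and suitably shifted. Then $W^a_k[\frac12]\otimes W^a_k[-\frac12]$ has exactly two composition factors. Up to scalar multiples of their Lax matrices, they are
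$$W^a_{k+1}\otimes W^a_{k-1}\qquad\text{and}\qquad\bigotimes_{b\sim a}W^b_k$$
[Nak, Theorem 1.1]. For $a\in\{1,+,-\}$, the module $W^a_2$ is irreducible over $\mathfrak g$ [Ch].

**(Y4)** The primitive simple modules of highest weight $\omega_a$ are the shifts of $W_1^a$ [AMR]. The module $W_1^a[x]\otimes W_1^a[-x]$ is simple for $0\le x<\frac12$ [FM].

The results of [Nak, Ch, FM] concern quantum loop algebras. They pass to the Yangian through the equivalence of [GTL], which respects $q$-characters, and the isomorphism of presentations in [GRW].

**Lemma 3.3.** *A tensor product of primitive Lax modules is primitive.*

*Proof.* Fix $w$ and apply all linear forms on $\operatorname{End}W'$ to $L_{W'}(w)$. The images of the resulting operators on $V$ span a nonzero $\mathfrak g$-submodule, which must be $V$. So $L_W(w)L_{W'}(w)=0$ forces $L_W(w)=0$. ∎

### 3.2. Fusion

**Notation 3.4.** The *narrow strip* is $|\operatorname{Re}w|\le\frac12$, and the *wide strip* is $|\operatorname{Re}w|\le\frac\eta2$. Put
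$$\varphi(w)=2\eta\prod_\pm\frac{\Gamma\big(1+\frac{1\pm2w}{4\eta}\big)}{\Gamma\big(\frac12+\frac{1\pm2w}{4\eta}\big)},\qquad \kappa_a(w)=\varphi\big(w+\tfrac{\eta-a}2\big)\,\varphi\big(w-\tfrac{\eta-a}2\big).$$
Then $\kappa_0(w)=N^2/4-w^2$, $\kappa_{\eta+1}=\kappa_{\eta-1}$ and
$$\kappa_a(w+\tfrac12)\,\kappa_a(w-\tfrac12)=\kappa_{a-1}(w)\,\kappa_{a+1}(w).\tag3$$
For $0\le a\le\eta$, the function $\kappa_a$ is even, real on the real axis, and holomorphic without zeros for $|\operatorname{Re}w|<(\eta+a+1)/2$. On the wide strip $|\kappa_a(w)|\asymp(1+|w|)^2$. Finally, with $u=w+\eta/2$,
$$z_a(w):=\kappa_a(w)\kappa_a(w+\eta)=\Big(u^2-\big(\tfrac{a+1}2\big)^2\Big)\Big(u^2-\big(\eta-\tfrac{a-1}2\big)^2\Big).\tag4$$

We fix the overall shift in (Y3) by $W^+_1=S^+$. Define

- $W_0=\mathbb C$, with Lax matrix $w^2-N^2/4$;
- $W_a=W^a_1$ for $1\le a<\eta$;
- $W_\eta=S^+\otimes S^-$ and $W_{\eta+1}=W_{\eta-1}$.

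**Proposition 3.5.** *Each $W_a$ has degree $2$ and satisfies $z_{W_a}=z_a$. Moreover $W_1=V$. For $1\le a\le\eta$ there is a Lax module $U_a$ of degree $4$ such that, in the Grothendieck ring,*
$$W_a[\tfrac12]\otimes W_a[-\tfrac12]=W_{a-1}\otimes W_{a+1}+U_a.\tag5$$
*It satisfies $z_{U_a}=z_{a-1}z_{a+1}$, and $L_{U_a}$ vanishes at an interior point of the wide strip.*

*Proof.* **Degrees.** Fix $k$. Let $d_a$ be the degree of $W^a_k$, and put $d_\eta=d_++d_-$. By (Y3) and Lemma 3.3,
$$d_{\eta-1}\le2d_\pm,\qquad d_{a-1}+d_{a+1}\le2d_a\quad(2\le a<\eta).$$
Hence $d_1\le d_2\le\dots\le d_\eta$.

For $k=1$ we have $d_1=d_\eta=2$, so all these degrees equal $2$.

For $k=2$, consider the composition factor $K^+$ of $S^+[\frac12]\otimes S^+[-\frac12]$ containing the highest weight vector $\zeta$, of weight $2\omega_+$. For a weight vector $e_v\in V$, the diagonal entry of $L_{K^+}(0)$ at $e_v\otimes\zeta$ is
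$$\big(\tfrac12-\langle v,\omega_+\rangle\big)\big(-\tfrac12-\langle v,\omega_+\rangle\big)=0.$$
The $\mathfrak g$-module $V\otimes K^+$ is generated by $V\otimes\zeta$ and has two irreducible summands. The invariant operator $L_{K^+}(0)$ is scalar on each. Taking $v=\varepsilon_1$ shows that the first scalar is zero, and the other diagonal entries then show that the second is zero. So $L_{K^+}(0)=0$, and likewise for $K^-$. Thus $d_\pm\le1$, and all $W^a_2$ have degree at most $2$.

**Scalars.** By the degree count, the factor $\bigotimes_{b\sim a}W^b_1$ in (Y3) occurs without an extra scalar when $a\neq1$. We have $z_{S^\pm}=u^2-N^2/4$. Comparing the values of $z$ gives first $W_1^-=S^-$, and then $z_{W_a}=z_a$ by descending induction and (3). Since $z_V=(u^2-1)(u^2-\eta^2)=z_1$, we get $W_1=V$.

For $a=1$, the extra scalar is a monic quadratic $\alpha$ with $\alpha(w)\alpha(w+\eta)=z_0(w)$. The only solution is $w^2-N^2/4$.

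This proves (5) for $a<\eta$, with $U_a$ the other composition factor. For $a=\eta$, multiply the relations at the nodes $+$ and $-$ and take
$$U_\eta=(W_{\eta-1}\otimes K^+)\oplus(W_{\eta-1}\otimes K^-)\oplus(K^+\otimes K^-).$$
The formula for $z_{U_a}$ follows from (3).

**Zeros.** We have seen that $L_{U_\eta}(0)=0$.

For $a=1$ and $w=(1-\eta)/2$, the Lax matrix of $V[\frac12]\otimes V[-\frac12]$ is proportional to $R_{01}(1)P_{02}=P_{02}R_{21}(1)$. It kills the traceless symmetric tensors in the last two factors. These form $U_1$ as a $\mathfrak g$-module, so $L_{U_1}$ vanishes there.

For $2\le a<\eta$, the matrix $L_{U_a}$ has a scalar factor $\beta$ of degree at least $2$, and $\beta(w)\beta(w+\eta)$ divides $z_{a-1}z_{a+1}$. In the variable $u$, the zeros of $z_{a-1}z_{a+1}$ are real, with absolute values in $[\frac a2,\eta-\frac a2+1]\subset[1,\eta]$. If $u_0$ is a zero of $\beta$, then both $u_0$ and $u_0-\eta$ are among them. This forces $0<u_0<\eta$. ∎

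### 3.3. Unitarity

**Definition 3.6.** A Lax module of degree $k$ is *unitary* if it has an inner product with $L_{ij}(w)^*=(-1)^kL_{ij}(-\bar w)$.

The modules $V$, $S^\pm$ and $W_0$ are unitary by inspection. Unitarity is preserved by tensor products and imaginary shifts. Unitary modules are semisimple, and the compact form of $\mathfrak g$ acts on them by skew-adjoint operators.

Both $L(w)\mapsto L(-w)$ and $L\mapsto L^t$ reverse products in (2). So, for any inner product on $W$, the formulas
$$L^\dagger_{ij}(w)=(-1)^kL_{ij}(-\bar w)^*,\qquad L^\sharp_{ij}(w)=L_{ji}(w)^{\top}$$
define Lax modules $W^\dagger$ and $W^\sharp$. For $1\le a<\eta$, the modules $W_a^\dagger$ and $W_a^\sharp$ are primitive and simple, have highest weight $\omega_a$, and have the same $z$ as $W_a$. By (Y4), both are isomorphic to $W_a$. The operation $\sharp$ permutes $S^+$ and $S^-$, so it also fixes the class of $W_\eta$.

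**Lemma 3.7.** *Let $W$ be unitary, and suppose that $W[x]\otimes W[-x]$ is simple for $0\le x<\frac12$. Then these modules are unitary, and so is each composition factor of $W[\frac12]\otimes W[-\frac12]$.*

*Proof.* The $\dagger$-dual of $W[x]\otimes W[-x]$ is $W[-x]\otimes W[x]$, which is isomorphic to it by (Y2). Hence the invariant Hermitian forms make up a real line. This line varies continuously with $x$, and its nonzero elements are nondegenerate. They are definite at $x=0$, hence for all $x<\frac12$.

Now let $x\to\frac12$ and use orthonormal bases. The matrices $L_{ij}(i\lambda)$ are Hermitian with bounded spectrum, so a subsequence of the modules converges to a unitary module. Traces of products of the $L_{ij}$ are continuous in $x$. The limit therefore has the same composition factors as $W[\frac12]\otimes W[-\frac12]$. ∎

**Proposition 3.8.** *The modules $W_a$ and $U_a$ are unitary. For $1\le a\le \eta$ and $0\le x\le\frac12$, the module $W_a[x]\otimes W_a[-x]$ has the class of a unitary module.*

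*Proof.* Suppose that $W_{a-1}$ and $W_a$ are unitary, with $a+1<\eta$. By (Y4) and Lemma 3.7, the simple module $W_{a-1}\otimes W_{a+1}$ is unitary. Since $W_{a+1}^\dagger\cong W_{a+1}$, the module $W_{a+1}$ carries an invariant Hermitian form. Its product with the form on $W_{a-1}$ is invariant, hence definite. So $W_{a+1}$ is unitary.

The remaining claims follow from Lemma 3.7, applied to the $W_a$ with $a<\eta$ and to $S^\pm$. ∎

## 4. Transfer matrices

For a Lax module $W$, let $L_j(w)$ denote $L_W(w)$ acting on $W$ and the $j$-th factor of $V^{\otimes n}$. Put
$$M_W(w)=L_1(w)\cdots L_n(w),\qquad T_W(w)=\operatorname{Tr}_WM_W(w),\qquad T_a=T_{W_a}.$$
The map $W\mapsto T_W$ is additive on exact sequences and multiplicative on tensor products. By (Y2), all the $T_W(w)$ commute. They also commute with $\mathfrak g$.

If $W$ is unitary, complex conjugation of matrix entries gives $T_W(w)^*=T_{W^\sharp}(-\bar w)$. So the transfer matrices of unitary modules have a common orthonormal eigenbasis, and
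$$T_a(w)^*=T_a(-\bar w).\tag6$$

### 4.1. Signs

**Lemma 4.1.** *Let $w=p-\frac12$. On the zero weight space of $V^{\otimes n}$, the matrices $T_{S^\pm}(w)$ are conjugate to the row transfer matrices of the weights (1), by one diagonal matrix of signs. The weight of the auxiliary vector in the trace is the vertical increment in column $0$.*

*Proof.* Realize $S^+\oplus S^-$ as a Fock space with basis $\mathcal S$. For $v\in\mathcal V$, let $\gamma_v$ be the Clifford generator sending $s$ to $\pm(s+v)$ if $s+v\in\mathcal S$, and to $0$ otherwise. Put $c_v=\gamma_v+\gamma_{-v}$. Then
$$c_v^2=1,\qquad c_vc_{v'}=(-1)^{1+\langle v,v'\rangle}c_{v'}c_v.$$
In the weight basis of $V$, the entries of $w-\Omega$ are
$$L_{v'v}=(w-\tfrac12)\delta_{vv'}+\gamma_{v'}^*\gamma_v.$$
Indeed, both sides are invariant and agree on the two summands of $V\otimes S^\pm$.

By Lemma 2.3, the nonzero terms of $\operatorname{Tr}(L_{v_1'v_1}\cdots L_{v_n'v_n})$ are the rows of faces with nonzero weight. Such a row has vertical increments $s_0,\dots,s_n=s_0$, where $s_j=s_{j-1}+v'_j-v_j$. The term is the weight of the row times the sign
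$$(-1)^{n_+}\,c_{v_1'}c_{v_1}\cdots c_{v_n'}c_{v_n},\qquad n_+=\#\{j:\langle v_j,s_j\rangle=\tfrac12\}.$$

Since $\sum v_j=\sum v'_j=0$, the products $\epsilon(v)=c_{v_1}\cdots c_{v_n}$ and $\epsilon(v')$ are scalars $\pm1$. Moving each $c_{v_j}$ to the right produces the exponent $\binom n2+\sum_{j<k}\langle v_j,v_k'\rangle$. Using $\sum_{k>j}v_k'=\sum_{k>j}v_k+s_n-s_j$, we find
$$\sum_{j<k}\langle v_j,v_k'\rangle=-\frac n2-\sum_j\langle v_j,s_j\rangle=-n_+.$$
As $\binom n2$ is even, the total sign is $\epsilon(v')\epsilon(v)$. ∎

### 4.2. Reflection positivity

Identify $V^{\otimes n}$ with $\operatorname{End}(V^{\otimes n/2})$ by
$$e_{i_1\dots i_n}\mapsto|i_1\dots i_{n/2}\rangle\langle i_n\dots i_{n/2+1}|.$$
The inner product becomes the Hilbert–Schmidt product.

**Lemma 4.2.** *If $W$ is unitary, $\lambda\in\mathbb R$ and $O\in\operatorname{End}W$ is positive semidefinite, then $\operatorname{Tr}_W(O\,M_W(i\lambda))$ is completely positive. The map $T_W(i\lambda)$ is nonzero unless $L_W(i\lambda)=0$.*

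*Proof.* The entries $L_{ij}(i\lambda)$ are all Hermitian or all skew-Hermitian, and $n/2$ is even. So the product of the last $n/2$ entries is the adjoint of their product in reverse order. Let $A_{\alpha\beta}$ be the matrix coefficients in $W$ of $L_1\cdots L_{n/2}$. The map is then
$$X\mapsto\sum O_{\gamma\alpha}A_{\alpha\beta}XA_{\gamma\beta}^*,$$
which is completely positive. A nonzero normal matrix $L_{ij}(i\lambda)$ is not nilpotent, so in that case some $A_{\alpha\beta}$ is nonzero. ∎

Fix $n+1$ distinct real numbers $\lambda_k$ and put $\Phi=\sum_kT_V(i\lambda_k)$.

**Proposition 4.3.** *The largest eigenvalue of $\Phi$ is simple. Its unit eigenvector $\psi$ can be chosen positive definite. It is $\mathfrak g$-invariant and is an eigenvector of every $T_W(w)$.*

*Proof.* By interpolation, the span of the operators $A_{\alpha\beta}$ occurring in $\Phi$ contains the matrix coefficients of $L_1\cdots L_{n/2}$ at $w=-\eta/2$. There $L_V=\eta P$, so these coefficients are the products of the cyclic shift with the matrix units of one tensor factor. They generate $\operatorname{End}(V^{\otimes n/2})$.

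Thus $\Phi$ is an irreducible completely positive map, and the Perron–Frobenius theorem [EH] applies. The last claims hold because $\Phi$ commutes with $\mathfrak g$ and with the $T_W(w)$. ∎

Let $\Lambda_W(w)$ be the eigenvalue of $T_W(w)$ on $\psi$. For another vector $\chi$ of the common eigenbasis, let $\Lambda_W^\chi(w)$ be its eigenvalue and put
$$\tau_W(w)=\Lambda^\chi_W(w)/\Lambda_W(w).$$
We regard $\tau_W(w)$ as a function of $\chi$, and write $\Lambda_a,\tau_a$ when $W=W_a$. Note that $\tau_0=1$.

A completely positive map with a positive definite eigenvector has the corresponding eigenvalue as its spectral radius. So if $W$ is unitary and $L_W(i\lambda)\ne0$, then
$$\Lambda_W(i\lambda)>0,\qquad|\tau_W(i\lambda)|\le1.\tag7$$
Moreover, by Lemma 4.2,
$$O\mapsto\langle O\rangle_{W,i\lambda}:=\big\langle\psi,\operatorname{Tr}_W(O\,M_W(i\lambda))\psi\big\rangle\big/\Lambda_W(i\lambda)\tag8$$
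is a $\mathfrak g$-invariant state on $\operatorname{End}W$.

For a function $F$ on the narrow strip, write $F^\pm(\lambda)=F(\pm\frac12+i\lambda)$. Put
$$Y_a(\lambda)=\frac{\Lambda_{U_a}(i\lambda)}{\Lambda_{a-1}(i\lambda)\Lambda_{a+1}(i\lambda)}\ge0.$$
If $Y_a(\lambda)=0$, then $L_{U_a}(i\lambda)=0$, and terms involving $U_a$ are omitted below.

**Proposition 4.4.** *For $1\le a\le\eta$, the polynomial $\Lambda_a$ has no zeros in the narrow strip, and $|\tau_a|\le1$ there. Moreover $\tau_a(-\bar w)=\overline{\tau_a(w)}$, and*
$$1-|\tau_a^+(\lambda)|^2=\frac{(1-\tau_{a-1}\tau_{a+1})(i\lambda)+Y_a(\lambda)\,(1-\tau_{U_a}(i\lambda))}{1+Y_a(\lambda)}.\tag9$$

*Proof.* Let $w=x+i\lambda$. By (6), the eigenvalues of $T_a(w)T_a(-\bar w)$ are the numbers $|\Lambda_a^\chi(w)|^2$. By Proposition 3.8, this product is the transfer matrix of a unitary module at $i\lambda$.

For $|x|<\frac12$ that module is primitive by Lemma 3.3, and (7) applies. For $|x|=\frac12$, relation (5) gives
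$$|\Lambda_a^+|^2=(1+Y_a)\,\Lambda_{a-1}\Lambda_{a+1}>0.\tag{10}$$
Dividing relation (5) for $\chi$ by (10) gives (9). ∎

### 4.3. The leading eigenvalue

**Lemma 4.5.** *For $w$ in the wide strip and any operator $O$ on the auxiliary space,*
$$\|\operatorname{Tr}(O\,M_{W_a}(w))\|\le C\|O\|\,|\kappa_a(w)|^n,\qquad \|\operatorname{Tr}(O\,M_{U_a}(w))\|\le C\|O\|\,|b_a(w)\,\kappa_{a-1}(w)\kappa_{a+1}(w)|^n.$$
*Here $b_a$ is a conformal map from the wide strip onto the unit disc, vanishing at a zero of $L_{U_a}$.*

*Proof.* Let $W$ be one of these modules, and let $\kappa$ be $\kappa_a$ or $\kappa_{a-1}\kappa_{a+1}$ accordingly.

If $\operatorname{Re}w=-\eta/2$, then $-\bar w=w+\eta$. Unitarity and (Y1) give $L(w)^*L(w)=z_W(w)=|\kappa(w)|^2$. So $M_W(w)$ is $|\kappa(w)|^n$ times a unitary operator.

If $\operatorname{Re}w=\eta/2$, the same holds with $L^t$ in place of $L$. This replacement transposes $\operatorname{Tr}(O\,M_W)$ and so preserves its norm.

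Now apply the maximum principle to the bounded holomorphic function $\operatorname{Tr}(O\,M_W)/\kappa^n$. For $W=U_a$ it has a zero of order at least $n$, so we may first divide by $b_a^n$. ∎

Let $k(\lambda)=1/\cosh(\pi\lambda)$. A bounded harmonic function $F$ on the narrow strip, continuous up to the boundary, satisfies
$$F(i\lambda)=\big(k*\tfrac12(F^++F^-)\big)(\lambda).\tag{11}$$
If $F\ge0$, Harnack's inequality gives $F(i\lambda)\le e^{\pi|\lambda-\lambda'|}F(i\lambda')$.

**Lemma 4.6.** *There is $\epsilon_0>0$ with the following property. Let $u_a,v_a:\mathbb R\to[0,M]$ for $1\le a\le\eta$, and put $u_0=0$ and $u_{\eta+1}=u_{\eta-1}$. Suppose that $u_a\le k*v_a$ everywhere, and that*
$$v_a\le\tfrac12(u_{a-1}+u_{a+1})+\epsilon_0u_a+\epsilon\qquad\text{on }[-\rho,\rho].$$
*Then $u_a(\lambda)$ and $v_a(\lambda)$ are at most $C(Me^{-c(\rho-|\lambda|)}+\epsilon)$.*

*Proof.* The numbers $\theta_a=\sin\frac{\pi a}{2\eta}$ satisfy $\frac12(\theta_{a-1}+\theta_{a+1})=\cos\frac\pi{2\eta}\cdot\theta_a$. Also $k*\cosh(c\,\cdot)=\cosh(c\,\cdot)/\cos\frac c2$. Choose $c$ and $\epsilon_0$ so that
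$$q:=\big(\cos\tfrac\pi{2\eta}+\epsilon_0\big)\big/\cos\tfrac c2<1.$$
Put $\omega(\lambda)=Me^{-c\rho}\cosh(c\lambda)+\epsilon$, and let $J$ be the supremum of $v_a/(\theta_a\omega)$. Then $u_a\le J\theta_a\omega/\cos\frac c2$. Outside $[-\rho,\rho]$ we have $v_a\le2\omega$, and inside we have $v_a\le qJ\theta_a\omega+\omega$. Hence $J\le\max(2/\theta_1,\ qJ+1/\theta_1)$, which bounds $J$. ∎

**Proposition 4.7.** *The following hold for $1\le a\le\eta$.*

1. *$|\Lambda_a|\ge|\kappa_a|^n$ on the narrow strip.*
2. *$Y_a\le C$, and $Y_a\to0$ locally uniformly as $n\to\infty$.*
3. *For each $n$, let $F_1,\dots,F_\eta$ be bounded harmonic functions on the narrow strip, continuous up to the boundary. Put $F_0=0$ and $F_{\eta+1}=F_{\eta-1}$. Suppose that*
$$|F_a(i\lambda)|\le C,\qquad|F_a^+(\lambda)+F_a^-(\lambda)-F_{a-1}(i\lambda)-F_{a+1}(i\lambda)|\le CY_a(\lambda).$$
*Then $F_a(i\lambda)$ and $F_a^+(\lambda)+F_a^-(\lambda)$ tend to $0$ locally uniformly.*
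4. *$\Lambda_a/\kappa_a^n\to1$ locally uniformly in the interior of the wide strip.*

*Proof.* By Proposition 4.4, $\ell_a=\log|\Lambda_a/\kappa_a^n|$ is bounded and harmonic on the narrow strip, and $\ell_0=0$. By (3) and (10),
$$\ell_a^++\ell_a^-=2\ell_a^+=\ell_{a-1}(i\lambda)+\ell_{a+1}(i\lambda)+\log(1+Y_a).\tag{12}$$
Let $u_a$ be the negative part of $\ell_a(i\lambda)$, and put $v_a=\frac12(u_{a-1}+u_{a+1})$. By (11) and (12), Lemma 4.6 applies with $\epsilon=0$ and any $\rho$. So $u_a=0$. Then (12) gives $\ell_a^\pm\ge0$, which proves part 1.

Together with Lemma 4.5, this gives $Y_a(\lambda)\le C|b_a(i\lambda)|^n$, which is part 2.

For part 3, apply Lemma 4.6 to $u_a=|F_a(i\,\cdot)|$ and $v_a=\frac12|F_a^++F_a^-|$. Let $n\to\infty$ and then $\rho\to\infty$.

Part 3 applies to the $\ell_a$, by (12) and Lemma 4.5. Thus $\Lambda_a/\kappa_a^n\to1$ on the imaginary axis, where it is positive. Part 4 follows from Lemma 4.5 and Vitali's theorem. ∎

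**Proposition 4.8.** *Let $w=p-\frac12$. For every eigenvector $\chi$ and every $\lambda\in\mathbb R$,*
$$1-|\tau_\eta(w)|\ \ge\ c\,e^{-\pi|\lambda|}\,\big(1-|\tau_1(i\lambda)|\big).$$

*Proof.* Put $m_a(\lambda)=1-|\tau_a(i\lambda)|$. As $\tau_a(i\lambda)$ is real, $m_a$ is the minimum of the two nonnegative harmonic functions $1\pm\operatorname{Re}\tau_a$. So it satisfies Harnack's inequality.

For $a\ge2$, equation (9) and the bound $Y_a\le C$ give
$$1-|\tau_a^\pm(\lambda)|\ge c\,m_{a-1}(\lambda)\ge c\,e^{-\pi|\lambda|}m_{a-1}(0).$$
Since $|\tau_a|$ is subharmonic, it follows that $m_a(0)\ge c\,m_{a-1}(0)$ and that $1-|\tau_\eta(w)|\ge c\,m_{\eta-1}(0)$. Finally $m_1(0)\ge e^{-\pi|\lambda|}m_1(\lambda)$. ∎

We can now prove Theorem B.

**Theorem 4.9.** *Let $w=p-\frac12$. The eigenvalue $\Lambda_\eta(w)$ of $T_\eta(w)$ is simple and strictly dominant. The torus measures converge as $m\to\infty$ to a measure $\mu_n$, and*
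$$\lim_{n\to\infty}\lim_{m\to\infty}Z_{n,m}^{1/(2nm)}=\varphi(w).$$

*Proof.* Suppose that $|\tau_\eta(w)|=1$ for some $\chi\ne\psi$. By Proposition 4.8, $|\tau_1(0)|=1$, so $\tau_1$ is constant. It tends to $1$ at infinity. Hence $\chi$ and $\psi$ have the same eigenvalue for $\Phi$, contradicting Proposition 4.3.

By Lemma 4.1, $T_\eta(w)$ is conjugate on the zero weight space to the transfer matrix of two consecutive rows. That space contains $\psi$. So the measures converge, and $Z_{n,m}\sim\Lambda_\eta(w)^m$. We conclude by Proposition 4.7(4), as $\kappa_\eta=\varphi^2$. ∎

## 5. Sum rules

### 5.1. The spectral measure

Fix a unit vector $\xi\in\mathbb R^N$, viewed in the Cartan subalgebra. Put
$$T_W(w;t)=\operatorname{Tr}_W\big(e^{t\xi}M_W(w)\big),\qquad A_W(w)=\partial_tT_W(w;0).$$
For fixed $t$ these matrices are again additive and multiplicative in $W$, so they commute.

The corresponding deformation $\Phi(t)$ of $\Phi$ has a simple eigenvector $\psi(t)$ near $\psi$, of weight zero. We normalize it by $\langle\psi,\psi(t)\rangle=1$, and write $\Lambda_W(w;t)$ for the eigenvalues on it. Their first derivatives in $t$ vanish at $t=0$, because $\psi$ is invariant.

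Expand $\psi'(0)=\sum_{\chi\neq\psi}x_\chi\chi$, and let $\nu$ be the measure giving mass $|x_\chi|^2$ to $\chi$. Put
$$\delta_W(w)=\partial_t^2\Lambda_W(w;0)/\Lambda_W(w),\qquad \beta_W(w)=\big\langle\psi,\operatorname{Tr}_W(\xi^2M_W(w))\psi\big\rangle/\Lambda_W(w).$$

**Lemma 5.1.** *Take finitely many pairs $(W_j,w_j)$, where the $W_j$ are arbitrary unitary modules and $\Lambda_{W_j}(w_j)\ne0$. Use the index $j$ for quantities attached to the $j$-th pair. Then*
$$\delta_j=\beta_j-2\int(1-\tau_j)\,d\nu,\qquad \frac{\langle\psi,A_1A_2\psi\rangle}{\Lambda_1\Lambda_2}=-\int(1-\tau_1)(1-\tau_2)\,d\nu,\tag{13}$$
$$\partial_t^2\Big|_{t=0}\frac{\langle\psi,\prod_jT_j(t)\,\psi\rangle}{\prod_j\Lambda_j}=\sum_j\delta_j+2\int\Big(1-\prod_j\tau_j\Big)d\nu.\tag{14}$$

*Proof.* For real $t$ we have $\Phi(t)^*=\Phi(-t)$, since $\xi$ is a purely imaginary matrix on $V$. So $\psi(-t)$ is a left eigenvector of $T_W(w;t)$. Differentiating the two eigenvalue equations gives
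$$\langle\chi,A_W\psi\rangle=x_\chi(\Lambda_W-\Lambda_W^\chi),\qquad\langle\psi,A_W\chi\rangle=-\bar x_\chi(\Lambda_W-\Lambda_W^\chi).\tag{15}$$
This proves the second formula of (13). The first follows from $\partial_t^2\Lambda_W=\beta_W\Lambda_W+2\langle\psi,A_W\psi'(0)\rangle$.

By (15), the left side of (14) equals
$$\sum_j\beta_j-2\sum_{j<l}\int(1-\tau_j)\,\tau_{j+1}\cdots\tau_{l-1}\,(1-\tau_l)\,d\nu.$$
The sum over $j<l$ of the integrands telescopes to $\sum_j(1-\tau_j)-(1-\prod_j\tau_j)$. ∎

Put $\sigma=\tau_1(-\eta/2)$.

**Corollary 5.2.** *We have $|\sigma|=1$. For $w=p-\frac12$, $x\in\mathbb Z$ and $r\ge0$,*
$$\operatorname{Var}_{\mu_n}\langle\xi,h(x,2r)-h(0,0)\rangle=r\,\delta_\eta(w)+2\int\big(1-\sigma^x\tau_\eta(w)^r\big)\,d\nu.\tag{16}$$

*Proof.* The operator $\eta^{-n}T_V(-\eta/2;t)$ applies $e^{t\xi}$ to the first tensor factor and then shifts cyclically by one step. In particular $\sigma^n=1$. Its $n$-th power is the identity on the zero weight space, so $\delta_1(-\eta/2)=0$.

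By periodicity we may assume $x\ge0$. By Lemma 4.1, the normalized expectation of $T_\eta(w;t)^r\,T_V(-\eta/2;t)^x$ in $\psi$ is the moment generating function of the height difference. Its first derivative vanishes, and (14) gives the second. ∎

**Proposition 5.3.** *The following hold for $1\le a\le\eta$.*

1. *The integrals against $\nu$ of $1-\tau_a(i\lambda)$, $\operatorname{Re}(1-\tau_{U_a}(i\lambda))$ and $\operatorname{Re}(1-\tau_a^+(\lambda))$ are at most $C$.*
2. *$\operatorname{Re}\delta_a\to0$ locally uniformly on the narrow strip.*
3. *$\int(1-\tau_1(i\lambda))\,d\nu\to\frac1{2N}$ locally uniformly in $\lambda$.*

*Proof.* Let $W$ be $W_a$ or $U_a$, evaluated at $i\lambda$. Apply (14) to $r$ copies of $W$. The left side is the value on $\xi^2$ of the state (8) for $W^{\otimes r}$, so it is nonnegative. The integral on the right is bounded in $r$, by (7). Hence $\delta_W(i\lambda)\ge0$. Since $\beta_W(i\lambda)\le C$, formula (13) gives $\delta_W(i\lambda)\le C$ and the first two bounds of part 1.

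Differentiating the twisted form of (5) twice gives
$$\delta_a^++\delta_a^-=\frac{\delta_{a-1}+\delta_{a+1}+Y_a\,\delta_{U_a}}{1+Y_a}.$$
The function $\delta_a$ is rational, bounded on the narrow strip, and real on the imaginary axis. So the left side equals $2\operatorname{Re}\delta_a^\pm$, which therefore lies in $[0,C]$. Proposition 4.7(3) and the Poisson formula give part 2.

By Lemma 4.5 and Proposition 4.7(1), $|\beta_a^+|\le C$. This gives the last bound of part 1.

An invariant state on $\operatorname{End}V$ is the normalized trace, so $\beta_1(i\lambda)=1/N$. Part 3 now follows from (13). ∎

### 5.2. Two lines

Put $f_s=1-\tau_1(is)\in[0,2]$.

**Proposition 5.4.** *For real $s,t$ we have $\int f_sf_t\,d\nu\le C$ and*
$$\limsup_{n\to\infty}\int f_sf_t\,d\nu\le\frac C{1+(s-t)^2}.$$

*Proof.* Let $\langle\cdot\rangle$ be the state (8) of $V[is]\otimes V[it]$ at $0$. By (13) and invariance,
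$$\int f_sf_t\,d\nu=-\langle\xi\otimes\xi\rangle=-\langle\Omega\rangle/\dim\mathfrak g.$$
This proves the first bound. It remains to estimate $\langle\Omega\rangle$ for large $|s-t|$.

**An additive quantity.** Fix $t$, and take a second auxiliary space $V$ with monodromy $M_V=M_V(it)$. For a Lax module $W$, let $\mathsf R=L_W(w-it-\eta/2)$ act on the two auxiliary spaces. Relation (2) gives
$$\mathsf R\,M_W(w)\,M_V=M_V\,M_W(w)\,\mathsf R.\tag{17}$$
Where $\mathsf R$ is invertible, define $\Psi_W(w)$ by
$$\Lambda_W(w)\Lambda_V(it)\,\Psi_W(w)=\big\langle\psi,\operatorname{Tr}_{W\otimes V}\big(\mathsf R^{-1}\,\partial_w\mathsf R\;M_W(w)M_V\big)\psi\big\rangle.$$
The right side is additive on exact sequences, since all the operators are block triangular.

We claim that $\Psi_{W\otimes W'}=\Psi_W+\Psi_{W'}$. With $\mathsf R=\mathsf R_1\mathsf R_2$ we have
$$\mathsf R^{-1}\partial\mathsf R=\mathsf R_2^{-1}(\mathsf R_1^{-1}\partial\mathsf R_1)\mathsf R_2+\mathsf R_2^{-1}\partial\mathsf R_2.$$
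In the second term, the trace over $W$ gives a factor $T_W$ on the left. In the first term, (17) and cyclicity of the trace turn $M_WM_{W'}M_V$ into $M_WM_VM_{W'}$ and remove $\mathsf R_2^{\pm1}$. The trace over $W'$ then gives a factor $T_{W'}$ on the right. As $\psi$ is a left and right eigenvector, the claim follows.

**Its limit.** By (4), $\mathsf R$ is invertible on the narrow strip for $W=W_a$ with $a\ge1$. It is invertible on the imaginary axis for $W_0$ and the $U_a$. So, for $a\ge 1$, the rational function $\Psi_a$ is bounded on the narrow strip, and (5) gives
$$\Psi_a^++\Psi_a^-=\frac{\Psi_{a-1}+\Psi_{a+1}+Y_a\Psi_{U_a}}{1+Y_a}.$$
For imaginary $w$, the operator $\mathsf R$ is $|z_W|^{1/2}$ times a unitary operator, so $\|\mathsf R^{-1}\partial\mathsf R\|\le C$. Since $\Psi_W(w)$ is then the value of a state on this operator, $|\Psi_W(w)|\le C$.

Put $F_a(w)=\Psi_a(w)-(\kappa_a'/\kappa_a)(w-it-\eta/2)$. Then $F_0=0$, and by (3) the hypotheses of Proposition 4.7(3) hold. With $u=i(s-t)$, we obtain
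$$\lim_{n\to\infty}\Psi_1(is)=(\kappa_1'/\kappa_1)(u-\eta/2).\tag{18}$$

**Expansion.** For $W=V$ we have $\mathsf R=u(u-\eta)R(u)$. On the three summands of $V\otimes V$, the operator $\Omega$ has eigenvalues $1$, $-1$ and $-1-2\eta$. The corresponding eigenvalues of $\mathsf R$ are
$$(u-1)(u-\eta),\qquad(u+1)(u-\eta),\qquad(u+1)(u+\eta).$$
Therefore, uniformly in $n$,
$$\Psi_1(is)=\frac2u+\frac{\eta+\langle\Omega\rangle}{u^2}+\frac{1+\eta^2}{u^3}+O(u^{-4}).$$

By Stirling's formula, $\varphi'/\varphi$ has an odd asymptotic expansion in vertical strips. The identity $\varphi(x+\frac\eta2)\varphi(x-\frac\eta2)=N^2/4-x^2$ determines its first terms:
$$\frac{\varphi'}\varphi(x)=\frac1x+\frac{2\eta+1}{4x^3}+O(x^{-5}),\qquad\text{so}\qquad\frac{\kappa_1'}{\kappa_1}(x)=\frac2x+\frac{\eta^2+2}{2x^3}+O(x^{-5}).$$
At $x=u-\eta/2$, the last expression is
$$\frac2u+\frac\eta{u^2}+\frac{1+\eta^2}{u^3}+O(u^{-4}).$$
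Comparing with (18) gives $\limsup_n|\langle\Omega\rangle|=O(|u|^{-2})$. ∎

## 6. Fluctuations

In this section $w=p-\frac12$, and $D_n(x,r)$ denotes the variance (16). By Proposition 5.3(2),
$$D_n(x,r)=2\int\operatorname{Re}\big(1-\sigma^x\tau_\eta(w)^r\big)\,d\nu+o(1).\tag{19}$$

### 6.1. The lower bound

**Proposition 6.1.** *For all $r\ge C$ and all $x$, we have $\liminf_nD_n(x,r)\ge c\log r$.*

*Proof.* Put $\rho=(\log r)/(2\pi)$ and $B=\int_0^\rho f_s\,ds$. By Propositions 5.3(3) and 5.4 and bounded convergence,
$$\int B\,d\nu=\frac\rho{2N}+o(1),\qquad\int B^2\,d\nu\le C\rho+o(1).$$
So there is a constant $B_0\ge1$ with
$$\int_{B\le B_0}B\,d\nu\ge\frac\rho{4N}-o(1).\tag{20}$$

Suppose that $\rho\ge B_0$, and consider $\chi$ with $B\le B_0$. We claim that $1-|\tau_1(is)|\ge B/\rho$ for some $s\in[0,\rho]$. If $\tau_1(is)\ge0$ on the whole interval, then $1-|\tau_1(is)|=f_s$, whose average is $B/\rho$. Otherwise $\tau_1(is)$ is negative somewhere. It is also nonnegative somewhere, since $B/\rho\le1$. So it vanishes at some point, and the claim holds again.

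Proposition 4.8 now gives $1-|\tau_\eta(w)|\ge c\,e^{-\pi\rho}B/\rho$, which is at least $B/r$ for large $r$. Hence
$$1-|\tau_\eta(w)|^r\ge\tfrac12\min(1,B)\ge\frac B{2B_0}.$$
The integrand in (19) is at least $1-|\tau_\eta(w)|^r$, which is nonnegative for every $\chi$. We conclude by (20). ∎

### 6.2. The upper bound

**Proposition 6.2.** *For $r\ge2$, both $\limsup_nD_n(0,r)$ and $\limsup_nD_n(r,0)$ are at most $C\log r$.*

*Proof.* Fix $\rho\ge1$ and a small constant $c_0$, to be chosen below. Let $G$ be the set of $\chi$ such that
$$1-\tau_a(i\lambda)\le c_0\qquad\text{for all }1\le a\le\eta\text{ and }|\lambda|\le\rho.$$
By Harnack's inequality, if $\chi\notin G$ then $1-\tau_a(ij)\ge e^{-\pi}c_0$ for some $a$ and some integer $|j|\le\rho$. So Proposition 5.3(1) gives
$$\nu(G^c)\le C\rho.\tag{21}$$

**Pointwise estimates.** Take $n$ large. By Lemma 4.5 and Proposition 4.7(4), $|\tau_a|\le C$ on the rectangle $|\operatorname{Re}w'|\le\frac\eta2-\frac14$, $|\operatorname{Im}w'|\le\rho+1$.

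The function $1-\tau_a$ has nonnegative real part on the narrow strip and is real at $i\lambda$. So its modulus is at most $C(1-\tau_a(i\lambda))$ on the disc of radius $\frac1{64}$ about $\frac{15}{32}+i\lambda$. The three circles theorem, with radii $\frac1{64},\frac1{32},\frac14$, gives
$$|1-\tau_a^+(\lambda)|^2\le C\,(1-\tau_a(i\lambda))^{3/2}\qquad(|\lambda|\le\rho).\tag{22}$$
By a normal family argument, we may also choose $c_0$ so that on $G$
$$|1-\tau_a(x)|\le\tfrac12\qquad\text{for real }|x|\le\tfrac{\eta-1}2.\tag{23}$$

**The vertical direction.** Put
$$u_a(\lambda)=\int_G(1-\tau_a(i\lambda))\,d\nu,\qquad v_a(\lambda)=\int_G\operatorname{Re}(1-\tau_a^+(\lambda))\,d\nu.$$
These are bounded by Proposition 5.3(1), and $u_a=k*v_a$ by (11). We use the two elementary relations
$$2\operatorname{Re}(1-\tau)=(1-|\tau|^2)+|1-\tau|^2,\qquad 1-\tau\tau'\le(1-\tau)+(1-\tau')\quad(\tau,\tau'\in[-1,1]).$$
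With (9), (22) and Proposition 5.3(1), they give on $[-\rho,\rho]$
$$v_a\le\tfrac12(u_{a-1}+u_{a+1})+Cc_0^{1/2}u_a+CY_a.$$
Choose $c_0$ so that $Cc_0^{1/2}\le\epsilon_0$. Lemma 4.6 then bounds $u_a(0)$ and $v_a(0)$ by $Ce^{-c\rho}+o(1)$. Using Harnack's inequality if $|w|<\frac12$, we get
$$\int_G\operatorname{Re}(1-\tau_a(x))\,d\nu\le Ce^{-c\rho}+o(1)\qquad\text{for }x\in\{0,\pm\tfrac12,w\}.\tag{24}$$

The inequality $\operatorname{Re}(1-\tau^r)\le r^2\operatorname{Re}(1-\tau)$ holds on the unit circle, hence on the disc, as both sides are harmonic. By (19), (21) and (24),
$$\limsup_nD_n(0,r)\le C\rho+Cr^2e^{-c\rho}.$$

**The horizontal direction.** Let $\|\cdot\|$ be the norm of $L^2(G,\nu)$. Since $|1-\tau|^2\le2\operatorname{Re}(1-\tau)$ on the disc, (24) gives
$$\|1-\tau_a(x)\|^2\le Ce^{-c\rho}+o(1)\tag{25}$$
for $x\in\{0,\pm\frac12\}$. We extend this to the left in steps of $\frac12$.

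For real $|x|\le\frac{\eta-1}2$, relation (5) reads
$$1-\tau_a(x-\tfrac12)\,\tau_a(x+\tfrac12)=\frac{\Lambda_{a-1}\Lambda_{a+1}(1-\tau_{a-1}\tau_{a+1})+\Lambda_{U_a}-\Lambda^\chi_{U_a}}{\Lambda_{a-1}\Lambda_{a+1}+\Lambda_{U_a}},$$
with the right side evaluated at $x$. By (15), $\|\Lambda_{U_a}-\Lambda^\chi_{U_a}\|$ is at most the norm of $A_{U_a}(x)\psi$. By Lemma 4.5 and Proposition 4.7(4), this norm and $|\Lambda_{U_a}|$ are both $o(1)\cdot|\Lambda_{a-1}\Lambda_{a+1}|$. Using (23), we obtain
$$\|1-\tau_a(x-\tfrac12)\|\le C\big(\|1-\tau_a(x+\tfrac12)\|+\|1-\tau_{a-1}(x)\|+\|1-\tau_{a+1}(x)\|\big)+o(1).$$
By induction, (25) holds for all $a$ down to $x=-\frac{\eta-1}2$. One more step, with $a=1$, gives $\|1-\sigma\|^2\le Ce^{-c\rho}+o(1)$. Since $2\operatorname{Re}(1-\sigma^r)\le r^2|1-\sigma|^2$,
$$\limsup_nD_n(r,0)\le C\rho+Cr^2e^{-c\rho}.$$

In both directions, take $\rho$ to be a large constant times $\log r$. ∎

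We can now prove Theorem A.

**Theorem 6.3.** *For every plane measure, every unit vector $\xi$ and every $z=(x,y)\in\mathbb Z^2$,*
$$c\log(2+|y|)-C\le\operatorname{Var}\,\langle\xi,h(z)-h(0)\rangle\le C\log(2+|z|).$$

*Proof.* The height difference is a function of finitely many increments, each with finitely many values. Its variance therefore passes to subsequential limits.

The measures are invariant under translation by $e_1$ and $2e_2$. Changing $y$ by one changes the standard deviation by a bounded amount. So we may assume that $y=2r\ge0$. The lower bound is then Proposition 6.1. The upper bound follows from Proposition 6.2 and the triangle inequality. ∎

**Corollary 6.4.** *Let $X_j=\langle\xi,h(0,2j+2)-h(0,2j)\rangle$. Under every plane measure,*
$$\sum_{j\ge1}j\,|\operatorname{Cov}(X_0,X_j)|=\infty.$$

*Proof.* If the sum were finite, the variance of $X_0+\dots+X_{r-1}$ would be $Ar+O(1)$ for some constant $A$. This contradicts Theorem 6.3. ∎
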